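\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbb H}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\CM}{\underline{\mathrm{CM}}}

\begin{document}

\title{Fukaya categories of closed surfaces and closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

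\begin{abstract}
The Fukaya category of a surface with boundary is governed by a gentle algebra, and its indecomposable objects are curves with local systems. Haiden, Katzarkov and Kontsevich asked whether the objects are also geometric when the surface is closed. We prove that they are. For a closed surface of genus at least two, the indecomposable objects of the split-closed derived Fukaya category correspond bijectively to primitive oriented closed geodesics with an indecomposable local system. The proof uses the tameness of the mirror cusp singularity to lift each object to an open cover, where a dissection and its dual gentle algebra are available. As an application, we determine all spherical objects, with no hypothesis on their homology classes.
\end{abstract}

\maketitle

\section{Introduction}

The Fukaya category of a symplectic manifold is built from Lagrangian submanifolds. The category that enters homological mirror symmetry is larger, since one adds all iterated mapping cones and all their direct summands. It is rarely known whether these additional objects have a geometric meaning.

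For surfaces with boundary the answer comes from representation theory. The partially wrapped Fukaya category is the derived category of a graded gentle algebra, and its indecomposable objects are arcs and closed curves with local systems \cite{HKK,LP,OPS}. Labardini-Fragoso, Schroll and Valdivieso \cite{LSV} carried this description over to skew-gentle algebras, which arise from gentle algebras by an action of $\bZ/2$. They identify the dual of a dissection with the Koszul dual algebra, record a curve in the quotient orbifold by its crossings with a dissection, and match the resulting words with an algebraic list of indecomposables. Related results on orbifolds with boundary are found in \cite{AB,AP,BSW}.

A closed surface has no dissection of this kind, and no gentle algebra is attached to it. The torus can be treated through its mirror elliptic curve \cite{PZ}. For higher genus, the question whether all objects are geometric was raised in \cite{HKK}. Abouzaid \cite{Ab} computed the Grothendieck group of the category before summands are added. The strongest result that we know of is due to Auroux and Smith \cite{AS}: a \emph{spherical} object whose Chern character is a \emph{non-zero integral} homology class is a simple closed curve with a local system of rank one.

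Here we answer the question for all objects. Let $\Sigma$ be a closed oriented surface of genus $g\geq2$ with a hyperbolic metric, and let $K$ be an algebraically closed field containing $\bC$. We write $\cD_K$ for the split-closed derived category of the $\bZ/2$-graded Fukaya category of $\Sigma$ over $K$, in the balanced form used by Seidel \cite{Se11}. Given a primitive oriented closed geodesic $\gamma$, let $E(\gamma,m,\lambda)$ be the object defined by the local system on $\gamma$ whose monodromy is the Jordan block of size $m\geq1$ and eigenvalue $\lambda\in K^*$.

\bigskip
\noindent\textbf{Theorem A} (Theorems~\ref{thm:main} and~\ref{thm:novikov}) {\it
Every object of $\cD_K$ is isomorphic to a finite direct sum of objects $E(\gamma,m,\lambda)$. These objects are indecomposable and pairwise non-isomorphic. The same classification holds for the area-weighted Fukaya category over the Novikov field $\Lambda$, with $\lambda\in\Lambda^*$.}
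\bigskip

Dimensions of morphism spaces are therefore given by intersection numbers. In particular, we obtain the spherical objects that are not covered by \cite{AS}.

\bigskip
\noindent\textbf{Theorem B} (Theorem~\ref{thm:spherical}) {\it
In both settings, the spherical objects are exactly the objects $E(\gamma,1,\lambda)$ with $\gamma$ simple.}
\bigskip

Our plan resembles that of \cite{LSV}, with the group $\bZ$ in place of $\bZ/2$. We regard $\Sigma$ as the quotient of a surface that does carry gentle algebras, and we read objects as words by means of a dissection and the Koszul dual algebra. The difference is that the cover has to depend on the object.

The passage to an infinite cyclic cover is an idea of Auroux and Smith. It applies to an object that is fixed by a one-parameter subgroup of the torus $H^1(\Sigma;K^*)$, and they obtain such a subgroup from the fact that a spherical object has only one first-order deformation. Our main observation is that \emph{every} indecomposable object is fixed by such a subgroup, however many first-order deformations it has. By \cite{Se11,Ef}, the mirror of $\Sigma$ is a cusp singularity with a finite group action, and cusp singularities are tame \cite{Ka,DGK}. Thus indecomposables move in families of dimension at most one, whereas the torus has dimension $2g$. A comparison between curves and Cohen--Macaulay modules was made earlier for the pair of pants and the degenerate cusp $xyz=0$ in \cite{CJKR}.

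\section{Preliminaries}\label{sec:prelim}

This section collects the results that we use without proof. All complexes and $A_\infty$-categories are $\bZ/2$-graded. We write $\hom$ for a morphism complex, $\Hom^*$ for its cohomology and $\Hom$ for the even part of the cohomology.

\subsection{The Fukaya category}

Write $\Sigma=\bH/\Gamma$, where $\bH$ is the hyperbolic plane. An \emph{axis} is an oriented geodesic line in $\bH$ preserved by a non-trivial element of $\Gamma$. The $\Gamma$-orbits of axes are the primitive oriented closed geodesics of $\Sigma$. A \emph{brane} is a pair $(\gamma,V)$, where $\gamma$ is such a geodesic, equipped with its non-trivial spin structure, and $V$ is a local system of finite rank over $K$ on the circle $\gamma$.

The connection form on the unit tangent bundle is a primitive of the pulled-back area form, and it vanishes along geodesics. Hence closed geodesics are balanced in the sense of \cite[\S6]{Se11}. The area of a rigid disc is then determined by its corners, so no Novikov parameter is needed. Geodesics are also unobstructed, because their lifts to $\bH$ are embedded.

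Let $\cF_K$ be the Fukaya category whose objects are the branes, and let $\cD_K$ be the idempotent completion of $H^0(\Tw\cF_K)$. It is $\Hom$-finite, hence a Krull--Schmidt category. We use the following standard properties of Floer theory on surfaces; see \cite{Ab}, \cite[\S\S6--7]{Se11}, \cite[\S\S12--13]{Se08} and \cite[\S2]{AS}.

\begin{enumerate}[(F1)]
\item Each operation $\mu^d$ is a finite sum, over discs in $\Sigma$, of signed parallel transports along the boundary. The discs and signs depend neither on $K$ nor on the local systems. Reversing the orientation of a brane shifts it by one.

\item The complex $\hom((\gamma,V),(\gamma',V'))$ is a direct sum of subcomplexes, indexed by the $\Gamma$-orbits of pairs $(\ell,\ell')$ of axes over $\gamma$ and $\gamma'$.
\begin{itemize}
\item Disjoint axes contribute zero.
\item Axes crossing at $x$ contribute the \emph{crossing summand} $\Hom_K(V_x,V'_x)$. Its differential is zero and its parity is given by the sign of the crossing.
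\item Axes with the same underlying line contribute the \emph{parallel summand}. It is a Morse complex for $H^*(\gamma;\mathcal Hom(V,V'))$, shifted if the orientations differ.
\end{itemize}
A disc whose lift has sides on $\ell_0,\dots,\ell_d$ has its inputs in the summands $(\ell_{i-1},\ell_i)$ and its output in the summand $(\ell_0,\ell_d)$. The parallel summands form the usual $A_\infty$-category of local systems on a circle. In particular, extensions of local systems give exact triangles.

\item If the lines $\ell_0,\dots,\ell_d$ are distinct and no three are concurrent, the discs are the convex polygons with consecutive sides on these lines. To compute a product in cohomology, three concurrent lines may be moved slightly apart.

\item There is a natural duality between $\Hom^*(X,X')$ and $\Hom^{1-*}(X',X)$ on $\cD_K$. For $X=(\gamma,V)$, it is given by composing, projecting to $H^1(\gamma;\mathcal End\,V)$ and taking the trace.
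\end{enumerate}

\subsection{Covers and twists}

For a subgroup $H\subset\Gamma$, put $\Sigma_H=\bH/H$. A brane on $\Sigma_H$ is an $H$-orbit of axes with a local system. It is a closed geodesic or a line, according to whether the stabiliser of the axis in $H$ is infinite cyclic or trivial. Lifting the discs of $\Sigma$ gives $A_\infty$-operations for these branes, with $H$-orbits in (F2).

The closed branes form a category $\cF(\Sigma_H)$ with the properties (F1)--(F4). Pushing forward local systems gives a strict $A_\infty$-functor $p_*\colon\cF(\Sigma_H)\to\cF_K$. A brane that is a line has no unit, and we shall never use its parallel summand.

Let $\bT=\Hom(\Gamma,\mathbb G_m)\cong\mathbb G_m^{2g}$. A point $t\in\bT(K)$ is a flat line bundle on $\Sigma$. Since the boundary of a disc is contractible, tensoring all local systems with this bundle is an autoequivalence. We denote it by $X\mapsto X_t$.

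\subsection{The mirror singularity}

A \emph{chain} is a sequence of simple closed geodesics $c_1,\dots,c_{2g}$ in which neighbours cross once and all other pairs are disjoint. The classes of a chain form a basis of $H_1(\Sigma;\bZ)$, and its complement is a disc. Put
\[
W=x^{2g+1}+y^{2g+1}+z^{2g+1}-xyz,\qquad R_K=K[[x,y,z]]/(W),
\]
and let $G=\bZ/(2g+1)$ act with weights $(1,1,-2)$.

\begin{thm}[\cite{Se11} for $g=2$, \cite{Ef} for $g\geq3$]\label{thm:hms}
Let $\cF^0\subset\cF_\bC$ consist of the non-separating simple closed geodesics with trivial local system of rank one.
\begin{enumerate}
\item For $c,c'\in\cF^0$ there is an exact triangle $\Hom^*(c,c')\otimes c\to c'\to\tau_c(c')$, where $\tau_c$ is the Dehn twist.
\item Every chain split-generates $\cF^0$.
\item The $A_\infty$-category $\cF^0$ is Morita equivalent to the dg category of $G$-equivariant matrix factorisations of $W$ over $\bC[[x,y,z]]$.
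\end{enumerate}
\end{thm}

Part (2) is the generation criterion of \cite[\S6]{Se11}, applied to the relation $(\tau_{c_1}\cdots\tau_{c_{2g}})^{4g+2}=1$.

By \cite{Dy}, the category of matrix factorisations of $W$ over $K[[x,y,z]]$ is smooth, proper and idempotent complete, and is split-generated by the stabilised residue field. As $|G|$ is invertible, the same holds equivariantly, using the twists of this generator by characters. The endomorphism algebra of the generator commutes with field extension up to quasi-isomorphism. Hence the thick subcategory $\cD^0_K\subset\cD_K$ generated by $\cF^0$ satisfies
\begin{equation}\label{eq:hms}
\cD^0_K\simeq\CM^G(R_K),
\end{equation}
compatibly with extensions of $K$. The right-hand side is the stable category of $G$-equivariant maximal Cohen--Macaulay modules.

The ring $R_K$ is a cusp singularity: the exceptional divisor $Z$ of its minimal resolution $\pi$ is a cycle of rational curves.

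\begin{thm}[\cite{Ka,DG,DGK}]\label{thm:kahn}
For a maximal Cohen--Macaulay $R_K$-module $M$, put $\rho(M)=(\pi^*M)^{\vee\vee}|_Z$.
\begin{enumerate}
\item The vector bundle $\rho(M)$ determines $M$ up to isomorphism.
\item The non-free indecomposable modules correspond to the bundles $\cG\oplus\cO_Z^{\,n}$, where $\cG$ is indecomposable and generically generated by global sections, $H^1(\cG)=0$, and $n=h^0(\cG(Z))$.
\item An indecomposable vector bundle on $Z$ is obtained from sums of line bundles on the normalisation, glued by identity matrices and one Jordan block. In particular, it is defined over $\bC(\lambda)$ for some $\lambda\in K^*$.
\end{enumerate}
\end{thm}

\section{Closed geodesics as objects}\label{sec:geodesics}

In this section we show that the objects in Theorem~A are indecomposable and distinct. We then find generators that lift to a given cyclic cover.

\begin{lem}\label{lem:indec}
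The objects $E(\gamma,m,\lambda)$ have local endomorphism rings and are pairwise non-isomorphic.
\end{lem}

\begin{proof}
Let $E=(\gamma,V)$ and $E'=(\gamma',V')$. For $f\in\Hom(E,E')$, let $f_0$ be its component in $H^0(\gamma;\mathcal Hom(V,V'))$ if $\gamma=\gamma'$, and put $f_0=0$ otherwise.

We claim that $(f'f)_0=f'_0f_0$ for all $f'\in\Hom(E',E)$. By (F2), only triples of axes $(\ell,\ell',\ell)$ contribute to the left-hand side. If $\ell'$ crosses $\ell$, then the summands $(\ell,\ell')$ and $(\ell',\ell)$ have opposite parities, so they do not both occur in even morphisms. If $\ell'$ is the reverse of $\ell$, both inputs are classes in the first cohomology of a circle, and their product is zero. This leaves $\ell'=\ell$ and proves the claim.

Consequently $E\cong E'$ forces $\gamma=\gamma'$ and $V\cong V'$. Moreover, $f\mapsto f_0$ is a surjective homomorphism $\End(E)\to\End(V)$, whose kernel $J$ is the sum of the even crossing summands. It remains to show that $J$ is nilpotent.

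To a crossing $(\ell,\ell')$ assign the angle $\theta\in(0,\pi)$ from the first line to the second. We measure it in the direction for which it is the interior angle at an input of a polygon. At the output it is then the exterior angle. For a triangle with inputs $\theta_1,\theta_2$ and output $\theta_0$, the Gauss--Bonnet formula gives
\[
\theta_0=\theta_1+\theta_2+\text{area}\geq\theta_1+\theta_2.
\]
By continuity the inequality also holds for concurrent lines. The finitely many angles occurring in $J$ are positive and smaller than $\pi$, so $J$ is nilpotent.
\end{proof}

\begin{lem}\label{lem:generation}
We have $\cD^0_K=\cD_K$.
\end{lem}

\begin{proof}
Let $E=E(\gamma,m,\lambda)$. The category $\cF^0\otimes K$ is smooth, so the module over it defined by $E$, which has finite-dimensional values, is perfect. Hence there is a triangle $E'\to E\to E''$ with $E'\in\cD_K^0$ and $\Hom^*(\cD^0_K,E'')=0$. By (F4) we have $\Hom^*(E'',E')=0$, so $E\cong E'\oplus E''$.

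The geodesic $\gamma$ crosses some member of any chain, so $E'\neq0$ by (F2). Lemma~\ref{lem:indec} now gives $E\cong E'$.
\end{proof}

\begin{prop}\label{prop:kernel}
Let $a\in H^1(\Sigma;\bZ)$ be primitive. Then $\cD_K$ is split-generated by finitely many branes whose homology classes are annihilated by $a$.
\end{prop}

\begin{proof}
Take a chain, and orient $c_1$ and $c_3$ so that they cross $c_2$ with the same sign. The class with values $1$ on $c_1$, $-1$ on $c_3$ and $0$ on the other $c_i$ is primitive. The mapping class group acts transitively on primitive classes, so we may choose the chain such that this class is $a$.

Put $c=\tau_{c_1}\tau_{c_3}(c_2)$. Its class is $[c_2]\pm([c_1]+[c_3])$, so $a(c)=0$. Applying Theorem~\ref{thm:hms}(1) twice gives a morphism $c_2\to c$ whose cone is an extension of shifts of $c_1$ and $c_3$. These two curves are disjoint, so the extension splits. Therefore $c,c_2,c_4,c_5,\dots,c_{2g}$ split-generate the whole chain. Theorem~\ref{thm:hms}(2) and Lemma~\ref{lem:generation} complete the proof.
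\end{proof}

\section{Dissections of open covers and the dual gentle algebra}\label{sec:open}

Throughout this section, $H\subset\Gamma$ is a non-trivial finitely generated subgroup of infinite index. We show that every twisted complex over $\cF(\Sigma_H)$ is a direct sum of branes. This is a variant of \cite[Theorem~4.3]{HKK}; see also \cite{KWZ}. We give a proof because our curves need be neither exact nor $\bZ$-gradable.

\subsection{The dissection}

The group $H$ is free, and $\Sigma_H$ is the union of its compact convex core and finitely many funnels. All closed geodesics lie in the core. Adding the circles at infinity gives a compact surface with boundary, on each boundary component of which we mark one point.

Choose a dissection by arcs between marked points into polygons, each having exactly one boundary segment \cite{HKK,OPS}, and represent the arcs by complete geodesics. The \emph{sides} of a polygon $P$ are its edges $a_1,\dots,a_r$ other than the boundary segment. We orient them as the boundary of $P$, and number them so that $a_r,\dots,a_1$ follow each other in the direction used in (F3). Each arc occurs twice as a side, with opposite orientations.

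The dual graph of the dissection is a deformation retract of $\Sigma_H$. Thus primitive oriented closed geodesics correspond to primitive oriented closed walks without backtracking in this graph.

Next, move the ends of the arcs slightly along the circles at infinity, so that their order at each marked point is reversed. Axes are dense among all geodesic lines of $\bH$, so we may assume that the new arcs lift to axes. They are then branes on $\Sigma_H$. For a small enough move, two lifts cross exactly when they had a common endpoint before, and all these crossings lie outside the preimage of the core. The sequence of arcs crossed by a closed geodesic is unchanged.

The corners of $P$ now give odd morphisms $a_{u+1}\to a_u$. In a lift of $P$, two sides that are not neighbours are disjoint. By (F2), every $A_\infty$-operation on consecutive corners therefore vanishes, and
\[
T_P=(a_r\longrightarrow\dots\longrightarrow a_2\longrightarrow a_1)
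\]
is a twisted complex. For any twisted complex $E$ of closed branes, $\hom(T_P,E)$ is a finite-dimensional filtered complex with subquotients $\hom(a_u,E)$.

\begin{defn}
An object of the dg category $\cN$ consists of the following data:
\begin{itemize}
\item a finite-dimensional complex $V_a$ for each oriented arc $a$, where reversing $a$ shifts the complex;
\item for each polygon $P$, a complex $V_P=F^1\supset\dots\supset F^{r+1}=0$ with identifications $F^u/F^{u+1}=V_{a_u}$.
\end{itemize}
A morphism is a family of linear maps $(f_a,f_P)$ such that each $f_P$ is filtered and induces the maps $f_{a_u}$. We call the $f_a$ its \emph{diagonal entries}.
\end{defn}

Let $B$ be the gentle algebra whose vertices are the arcs, whose arrows are the corners, and whose non-zero paths are the sequences of consecutive corners of one polygon. It is the algebra of the dual dissection, and so the Koszul dual of the algebra of the dissection; compare \cite[Theorem~B]{LSV} and \cite{OPS}. The category $\cN$ is a concrete form of the category of $\bZ/2$-graded complexes of finitely generated projective $B$-modules.

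Taking the difference of the two diagonal entries at each arc gives an exact sequence of complexes
\begin{equation}\label{eq:glue}
0\to\hom_\cN(V,V')\to\bigoplus_P\hom_{\mathrm{filt}}(V_P,V'_P)\to\bigoplus_a\hom(V_a,V'_a)\to0.
\end{equation}
The Yoneda functors $\hom(a,-)$ and $\hom(T_P,-)$ together define an $A_\infty$-functor
\[
\Phi\colon\Tw\cF(\Sigma_H)\longrightarrow\cN.
\]
It is of the same type as the localised mirror functors of \cite{CHL}.

\subsection{Chords and bands}

For $u<v$, the \emph{chord} $(u,v)$ in $P$ is the filtered complex with one generator at level $u$ and one at level $v$, the first being mapped to the second. Either parity is allowed. For chords $c=(u,v)$ and $c'=(u',v')$, put
\[
\epsilon(c,c')=\begin{cases}1&\text{if }u\leq u'<v\leq v'\text{ or }u'<u\leq v'<v,\\0&\text{otherwise.}\end{cases}
\]
Draw the chords as segments between midpoints of sides, and push both ends of $c'$ slightly in the direction of increasing index. Then $\epsilon(c,c')$ is the number of crossings of the two segments.

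\begin{lem}\label{lem:chords}
The cohomology of $\hom_{\mathrm{filt}}(c,c')$ has dimension $\epsilon(c,c')$. If it is non-zero, then a cocycle generating it has a non-zero diagonal entry at every side common to $c$ and $c'$.
\end{lem}

\begin{proof}
Let $e_{ij}$ send the generator of $c$ at level $i$ to the generator of $c'$ at level $j$. This map is filtered exactly when $i\leq j$. Up to signs, the differential is given by
\[
e_{vu'}\mapsto e_{uu'}+e_{vv'},\qquad e_{uu'}\mapsto e_{uv'},\qquad e_{vv'}\mapsto e_{uv'}.
\]
The filtered part has non-zero cohomology in only two cases. In the first, it contains all four maps except $e_{vu'}$, and the cohomology is spanned by $e_{uu'}\pm e_{vv'}$. In the second, it is spanned by $e_{uv'}$ alone. These are the two cases in the definition of $\epsilon$.
\end{proof}

A closed walk without backtracking in the dual graph determines a cyclic sequence of chords. Given a primitive such walk, place a copy of $K^m$ at each crossing with an arc, in such a way that it is even in the polygon being entered. Let the differential along each chord be the identity, except along one chord, where it is an invertible Jordan block. We call the resulting object of $\cN$ a \emph{band}.

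\begin{prop}\label{prop:bands}
If $V\in\cN$ and every $V_P$ is acyclic, then $V$ is isomorphic in $H^0(\cN)$ to a direct sum of bands.
\end{prop}

\begin{proof}
As for any complex of projective modules, we may split off contractible summands until every $V_a$ has zero differential. By the normal form for filtered complexes \cite{Ba}, each $V_P$ is then a direct sum of chords. The triangular change of basis giving this normal form works equally for $\bZ/2$-gradings.

Coboundaries now have zero diagonal entries, so Lemma~\ref{lem:chords} describes the diagonal entries of all closed filtered maps. The chords with an end at a given side are totally ordered by the relation $\epsilon(c,c')=1$; this is the order of their other ends around $P$. Hence $V_{a_u}$ acquires a flag of graded subspaces, with one subquotient for each chord ending at $a_u$. The differential gives an odd isomorphism between the two subquotients that belong to the same chord. By the lemma, a family of even maps on the $V_{a_u}$ is the diagonal of a closed filtered map if and only if it preserves the flags and commutes with these isomorphisms. A filtered map with invertible diagonal is invertible.

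It follows that $V$ is determined up to isomorphism, compatibly with direct sums, by the following data. We have finitely many vector spaces, namely the even and odd parts of the $V_a$. Each carries two flags, one for each side of $a$. The subquotients of all the flags are matched in pairs, and each pair comes with an isomorphism.

This is the matrix problem of Gelfand--Ponomarev and Nazarova--Roiter \cite{GP,NR}, in the form given in \cite[\S4]{HKK}. Its indecomposables are indexed by walks that alternately pass from a subquotient to its partner and from one flag of a space to the other. A finite walk must end at an unmatched subquotient, and here there are none. So only primitive closed walks occur, each with an invertible Jordan block.

Along such a walk the parity changes once on each chord and once between the two sides of each arc. The parity on entering a polygon is therefore constant, and it is even for exactly one of the two directions of travel. The indecomposables are thus the bands defined above.
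\end{proof}

\subsection{Closed geodesics and bands}

\begin{lem}\label{lem:image}
The functor $\Phi$ sends closed branes with indecomposable local system to bands, and every band is obtained in this way up to isomorphism.
\end{lem}

\begin{proof}
Let $E=(\gamma,V)$. By (F2), $\hom(a,E)$ has zero differential and contains one fibre of $V$ for each crossing of $\gamma$ with $a$.

Fix a lift of a polygon $P$. An axis $\ell$ over $\gamma$ crosses either none of its sides or exactly two, say $a_u$ and $a_v$ with $u<v$. In the second case, the lines $a_v,\dots,a_u,\ell$ bound exactly one convex polygon. By (F2) and (F3), the differential of $\hom(T_P,E)$ is therefore the direct sum of the signed parallel transports along the segments of $\gamma$ in $P$.

Thus $\Phi(E)$ is a band on the walk of $\gamma$. Its monodromy is that of $V$, up to inversion and a sign that depend only on $\gamma$. Reversing $\gamma$ changes the parity, so all walks and all Jordan blocks occur.
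\end{proof}

\begin{lem}\label{lem:ff}
The functor $\Phi$ is fully faithful on cohomology.
\end{lem}

\begin{proof}
Every local system on a circle is an iterated extension of local systems of rank one. So it suffices to consider branes $E=(\gamma,V)$ and $E'=(\gamma',V')$ of rank one. After a shift, we may assume that $\gamma'$ is not the reverse of $\gamma$.

Once a lift of $P$ is fixed, a pair of chords of $\gamma$ and $\gamma'$ in $P$ determines a pair of axes. In this way $\hom_\cN(\Phi E,\Phi E')$ splits into subcomplexes indexed by the $H$-orbits of pairs $(\ell,\ell')$. By (F2), $\Phi$ respects this splitting.

\emph{The dimensions agree.} We compute each summand from \eqref{eq:glue} and Lemma~\ref{lem:chords}. Suppose first that $\ell\neq\ell'$. Their walks in the universal cover of the dual graph meet in a finite segment or not at all. If they do not meet, both summands vanish. If they share one polygon and no arc, the dimension is $\epsilon(c,c')$, which is $1$ exactly when the axes cross.

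Suppose that they share $k\geq1$ arcs. Each of these arcs contributes one dimension to the last term of \eqref{eq:glue}. Each of the $k-1$ polygons between them contributes one class to the middle term, with non-zero image at both adjacent arcs. The two polygons at the ends contribute $\epsilon_1$ and $\epsilon_2$ classes, where $\epsilon_i\in\{0,1\}$, again with non-zero image. The resulting map is bidiagonal, so it has maximal rank, and the cohomology of the summand has dimension $|\epsilon_1+\epsilon_2-1|$.

Now draw $\ell'$ using the pushed chords. The pushes on the two sides of an arc go in opposite directions, so this curve crosses $\ell$ once at each shared arc. In total it crosses $\ell$ exactly $k+(k-1)+\epsilon_1+\epsilon_2$ times. This number is odd exactly when the two axes cross. The dimension is therefore $1$ for crossing axes and $0$ for disjoint axes, as in (F2).

If $\ell=\ell'$, the same computation takes place around the closed walk. It gives dimension $2$ if the monodromies of $V$ and $V'$ agree and $0$ otherwise, again as in (F2).

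\emph{The functor is faithful.} Let $\xi$ span $H^1(\gamma;K)\subset\Hom^*(E,E)$. The extension defined by $\xi$ is the brane on $\gamma$ with a Jordan block of size two. By Lemma~\ref{lem:image}, its image is a band with a Jordan block of size two, which is not isomorphic to $\Phi E\oplus\Phi E$. Hence $\Phi(\xi)\neq0$.

Let $f\in\Hom^*(E,E')$ be non-zero and homogeneous. By (F4) there is an $f'$ such that the parallel component of $f'f$ is $\xi$. Since $\Phi$ respects the splitting, $\Phi(f'f)\neq0$, and so $\Phi(f)\neq0$.
\end{proof}

\begin{thm}\label{thm:open}
Every twisted complex over $\cF(\Sigma_H)$ is quasi-isomorphic to a direct sum of closed branes.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:image}, $\hom(T_P,E)$ is acyclic for every closed brane $E$, and hence for every twisted complex $E$. By Proposition~\ref{prop:bands} and Lemma~\ref{lem:image}, there is a direct sum $E'$ of closed branes with $\Phi E\cong\Phi E'$. Lemma~\ref{lem:ff} gives $E\cong E'$.
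\end{proof}

\section{Lifting objects to open covers}\label{sec:lifting}

In this section we prove that every indecomposable object of $\cD_K$ is a summand of an object that comes from one of the covers of Section~\ref{sec:open}. We express tameness in terms of fields of definition, since in this form it passes directly through the equivalence \eqref{eq:hms}.

Let $K\subset K'$ be algebraically closed fields. An indecomposable object $X\in\cD_K$ remains indecomposable over $K'$, because $\End(X)$ is a finite-dimensional local algebra with residue field $K$.

\begin{lem}\label{lem:tame}
Every indecomposable object of $\cD_{K'}$ is obtained by extension of scalars from $\cD_L$, for some algebraically closed field $K\subset L\subset K'$ of transcendence degree at most one over $K$.
\end{lem}

\begin{proof}
By \eqref{eq:hms} and Lemma~\ref{lem:generation}, we may work with an indecomposable object $X$ of $\CM^G(R_{K'})$. As $|G|$ is invertible, $X$ is a summand of the equivariant module induced from its underlying module. By the Krull--Schmidt theorem, it is a summand of $\Ind M'$ for some non-free indecomposable maximal Cohen--Macaulay module $M'$.

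Write $\rho(M')=\cG'\oplus\cO_Z^{\,n}$ as in Theorem~\ref{thm:kahn}. For some $\lambda\in K'$, the bundle $\cG'$ comes from a bundle $\cG$ over the algebraic closure $L$ of $K(\lambda)$ in $K'$. The conditions in Theorem~\ref{thm:kahn}(2) and the number $n$ are unaffected by field extension. Hence $\cG\oplus\cO_Z^{\,n}=\rho(M)$ for an $R_L$-module $M$.

The map $R_L\to R_{K'}$ is flat, it carries the minimal resolution to the minimal resolution, and double duals commute with flat base change. So $\rho(M\otimes_{R_L}R_{K'})\cong\rho(M')$, and Theorem~\ref{thm:kahn}(1) gives $M\otimes_{R_L}R_{K'}\cong M'$. The indecomposable summands of $\Ind M$ remain indecomposable over $K'$, and one of them becomes $X$.
\end{proof}

\begin{prop}\label{prop:stabiliser}
Let $X\in\cD_K$ be indecomposable. There is a primitive class $a\in H^1(\Sigma;\bZ)$ such that $X$ is fixed, up to isomorphism, by the characters $h\mapsto c^{a(h)}$ for all $c\in K^*$.
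\end{prop}

\begin{proof}
We first show that $S=\{t\in\bT\mid X_t\cong X\}$ is a closed subgroup. Write $X=(E,e)$, where $E$ is a twisted complex and $e\in\End(E)$ is an idempotent. By (F1), the complexes $\hom(E,E_t)$ and $\hom(E_t,E)$ have bases independent of $t$, in which the differentials and compositions are given by Laurent polynomials in $t$.

We have $X_t\cong X$ exactly when there are even cocycles $f$ and $f'$ in these two complexes whose composites are cohomologous to $e$ and $e_t$. This is the solvability of a finite system of polynomial equations over $K$ with parameter $t$. By Chevalley's theorem $S$ is constructible, and a constructible subgroup is closed. The same equations show that, for any algebraically closed extension $K'$ of $K$, the group $S(K')$ is the stabiliser of $X\otimes K'$.

Now let $K'$ be the algebraic closure of the function field $K(t_1,\dots,t_{2g})$ of $\bT$. Let $t\in\bT(K')$ be the generic point, and put $X'=X\otimes K'$. The object $X'_t$ is indecomposable, so it is defined over a field $L$ as in Lemma~\ref{lem:tame}. Since $2g>1$, some coordinate $t_i$ is transcendental over $L$. Choose an automorphism $\sigma$ of $K'$ over $L$ with $\sigma(t_i)=t_i+1$.

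By (F1), $\sigma$ acts semilinearly on $\cD_{K'}$. It fixes the objects defined over $L$, and it sends $X'_t$ to $X'_{\sigma(t)}$. Hence $\sigma(t)t^{-1}\in S(K')$. The $i$th coordinate of this point is $1+t_i^{-1}$, which does not lie in $K$. So $S$ is not finite. Its identity component is then a torus of positive dimension, and therefore contains the image of a primitive cocharacter $a$ of $\bT$.
\end{proof}

The next statement plays the role of the equivariance argument in \cite{AS}. We only need $X$ as a direct summand, and this allows a short proof.

\begin{prop}\label{prop:lift}
Let $X\in\cD_K$ be indecomposable. There are a non-trivial finitely generated subgroup $H\subset\Gamma$ of infinite index and a twisted complex $Y$ over $\cF(\Sigma_H)$ such that $X$ is a direct summand of $p_*Y$.
\end{prop}

\begin{proof}
Take $a$ as in Proposition~\ref{prop:stabiliser}, and let $N\subset\Gamma$ be its kernel. Choose split-generators as in Proposition~\ref{prop:kernel}, together with closed lifts to the infinite cyclic cover $\Sigma_N$. Let $A$ be the endomorphism $A_\infty$-algebra of their direct sum. It has an additional $\bZ$-grading by \emph{weight}, where weight $n$ consists of the morphisms from the chosen lifts to their $n$th translates. A twisted complex over $A$ that is homogeneous for the weight is the push-forward of a twisted complex over $\cF(\Sigma_N)$.

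Identify $\cD_K$ with the category of perfect $A$-modules, and let $M$ correspond to $X$. For $c\in K^*$, let $M_c$ be the pull-back of $M$ along the automorphism of $A$ that multiplies weight $n$ by $c^n$. This is the twist of $X$ by the character $c^{\pm a}$, so $M_c\cong M$ for all $c$.

Consider the $A$-module $\cM=M\otimes K[s,s^{-1}]$, in which an operation whose inputs from $A$ have total weight $n$ is multiplied by $s^n$. There are exact sequences
\[
0\longrightarrow\cM\xrightarrow{\ s-c\ }\cM\longrightarrow M_c\longrightarrow0.
\]
The $K[s,s^{-1}]$-module $\Hom^*(A,\cM)=H^*(M)[s,s^{-1}]$ is finitely generated. Since $M$ is perfect, so is $\Hom^*(M,\cM)$. Hence $s-c$ acts injectively on it for all but finitely many $c$. For such a $c$, the map $\Hom(M,\cM)\to\Hom(M,M_c)$ is surjective. Lifting an isomorphism $M\to M_c$ shows that $M$ is a direct summand of $\cM$ in the derived category of $A$.

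The module $\cM$ is graded by weight, with $s$ in weight one. It therefore has a weight-graded semifree resolution, which is a filtered union of finite homogeneous twisted complexes. As $M$ is compact, the split monomorphism $M\to\cM$ factors through one of them. Thus $X$ is a summand of the push-forward of a finite twisted complex over $\cF(\Sigma_N)$.

The geodesics in this twisted complex lie in a compact connected $\pi_1$-injective subsurface of $\Sigma_N$. Let $H\subset N$ be its fundamental group. The subsurface lifts to $\Sigma_H$, together with the geodesics and all their crossings. The push-forward from $\Sigma_H$ to $\Sigma_N$ is then bijective on the morphism complexes between these branes, so the twisted complex lifts to $\cF(\Sigma_H)$.
\end{proof}

\section{Indecomposable objects in the Fukaya category of a closed surface}

We now combine the preceding sections, first for the balanced category and then over the Novikov field.

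\begin{thm}\label{thm:main}
The map $(\gamma,m,\lambda)\mapsto E(\gamma,m,\lambda)$ is a bijection from the triples consisting of a primitive oriented closed geodesic of $\Sigma$, an integer $m\geq1$ and an element $\lambda\in K^*$ to the isomorphism classes of indecomposable objects of $\cD_K$.
\end{thm}

\begin{proof}
The map is well defined and injective by Lemma~\ref{lem:indec}. Let $X$ be indecomposable. By Proposition~\ref{prop:lift}, it is a summand of $p_*Y$ for a twisted complex $Y$ on an open cover $\Sigma_H$. By Theorem~\ref{thm:open}, $Y$ is a direct sum of closed branes. The push-forward of each of them is a local system of finite rank on a primitive closed geodesic of $\Sigma$. Putting the monodromies in Jordan form, we see that $p_*Y$ is a direct sum of objects $E(\gamma,m,\lambda)$. By the Krull--Schmidt theorem, $X$ is isomorphic to one of them.
\end{proof}

Let $\Lambda$ be the Novikov field with complex coefficients, real exponents and variable $q$; it is algebraically closed. In \cite{AS} each disc is counted with the weight $q^{\mathrm{area}}$. By Moser's theorem and a rescaling of the exponents, we may assume that the area form is the hyperbolic one. On geodesics the sums are finite by (F1), so we may allow all local systems over $\Lambda$, and not only the unitary ones.

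\begin{thm}\label{thm:novikov}
Theorem~\ref{thm:main} holds, with $K=\Lambda$, for the split-closed derived category of the area-weighted Fukaya category of $\Sigma$.
\end{thm}

\begin{proof}
Let $\cF^q$ have the same objects as $\cF_\Lambda$, with the weighted operations. For a crossing $x$, let $\theta(x)$ be the angle from the proof of Lemma~\ref{lem:indec}. For a generator of a parallel summand of Morse index $0$ or $1$, put $\theta=0$ or $\theta=\pi$ respectively. By the Gauss--Bonnet formula, a disc with inputs $x_1,\dots,x_d$ and output $x_0$ has area
\[
\theta(x_0)-\sum_{i=1}^d\theta(x_i)+(d-2)\pi.
\]
In the basis $q^{\theta(x)-\pi}x$, every operation of $\cF^q$ is therefore $q^{-\pi}$ times the corresponding operation of $\cF_\Lambda$.

Multiplying all operations by one scalar changes neither the twisted complexes nor the cocycles and coboundaries, and it only rescales composition. So the idempotent completion of $H^0(\Tw\cF^q)$ is equivalent to $\cD_\Lambda$, by a linear equivalence that preserves branes and thick subcategories. In particular it is split-generated by a chain. The category of \cite{AS} is also split-generated by a chain \cite[\S2]{AS}, and on a chain of geodesics it agrees with $\cF^q$. The two split-closed derived categories therefore coincide, and Theorem~\ref{thm:main} applies.
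\end{proof}

\section{Applications}

\subsection{Morphism spaces and spherical objects}

Let $i(\gamma,\gamma')$ be the number of $\Gamma$-orbits of ordered pairs of crossing axes over $\gamma$ and $\gamma'$. For distinct geodesics this is the geometric intersection number, and $i(\gamma,\gamma)$ is twice the self-intersection number. An object $X$ is \emph{spherical} if $\Hom^*(X,X)\cong H^*(S^1)$. The following holds in both the balanced and the area-weighted category.

\begin{thm}\label{thm:spherical}
If $\gamma'$ is not the reverse of $\gamma$, then
\[
\dim\Hom^*\bigl(E(\gamma,m,\lambda),E(\gamma',m',\lambda')\bigr)=mm'\,i(\gamma,\gamma')+2\min(m,m')\,\delta_{\gamma\gamma'}\delta_{\lambda\lambda'}.
\]
An object is spherical if and only if it is isomorphic to $E(\gamma,1,\lambda)$ for a simple closed geodesic $\gamma$.
\end{thm}

\begin{proof}
In (F2), the crossing summands give the first term and the parallel summand gives the second. A spherical object is indecomposable, so it is some $E(\gamma,m,\lambda)$ by Theorem~\ref{thm:main} or Theorem~\ref{thm:novikov}. Finally, $m^2\,i(\gamma,\gamma)+2m=2$ exactly when $m=1$ and $\gamma$ is simple.
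\end{proof}

Since reversing a geodesic is a shift, the formula determines the total dimension of $\Hom^*$ between any two objects.

\subsection{The singularity category of the mirror}

Reading \eqref{eq:hms} in the other direction, Lemma~\ref{lem:generation} and Theorem~\ref{thm:main} give a geometric model for equivariant modules over the cusp.

\begin{cor}
The indecomposable objects of $\CM^G(R_K)$ are in bijection with the triples $(\gamma,m,\lambda)$ of Theorem~\ref{thm:main}. Under this bijection, $\dim\underline{\Hom}(M,M')+\dim\operatorname{Ext}^1(M,M')$, computed equivariantly, is given by Theorem~\ref{thm:spherical}.
\end{cor}

\section{Example}

We close with an object that lies outside the scope of \cite{AS}, and that shows why Section~\ref{sec:open} has to be $\bZ/2$-graded. Let $g=2$, and let $\gamma$ be a separating simple closed geodesic. The object $X=E(\gamma,1,\lambda)$ is spherical. Since $\gamma$ is null-homologous, the stabiliser of $X$ is the whole torus $\bT$.

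Let $H$ be the fundamental group of one of the two one-holed tori bounded by $\gamma$. Then $\Sigma_H$ has a dissection by two arcs $a$ and $b$, with a single polygon whose sides are $a,b,\bar a,\bar b$. The dual gentle algebra $B$ has three arrows
\[
\alpha_1\colon a\to b,\qquad\alpha_2\colon b\to a,\qquad\alpha_3\colon a\to b,
\]
with relations $\alpha_2\alpha_1$ and $\alpha_3\alpha_2$, where paths are composed from left to right. The curve $\gamma$ passes through the polygon four times, from side $1$ to $2$, from $4$ to $1$, from $3$ to $4$, and from $2$ to $3$. By Lemma~\ref{lem:image}, the lift of $X$ corresponds to the band
\[
(\alpha_1)\,(\alpha_1\alpha_2\alpha_3)^{-1}\,(\alpha_3)\,(\alpha_2).
\]
If the arrows are given integer degrees $d_1,d_2,d_3$, then the degree changes along this band by
\[
(1-d_1)-(1-d_1-d_2-d_3)+(1-d_3)+(1-d_2)=2.
\]
So the band defines a $\bZ/2$-graded complex, but it defines a $\bZ$-graded complex for no grading of $B$.

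\end{document}
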